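\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scY}{\mathcal{Y}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\sfF}{\mathsf{F}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\FM}{\mathrm{FM}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Imag}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
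\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Stokes Matrices for the Quantum Cohomologies\\
of Symmetric Products and Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Dubrovin's conjecture on Stokes matrices, and its refinement
by the Gamma class, for the symmetric product orbifolds of Grassmannians
and rational surfaces, and for the Hilbert scheme of $n$ points on every
rational surface. The main step is a proof of the genus-zero crepant
resolution conjecture for these Hilbert schemes, in all curve classes
and with integral structures.
\end{abstract}

\section{Introduction}

The genus-zero Gromov--Witten invariants of a smooth projective variety
or orbifold $\scY$ define a family of products $\star_\tau$ on its
(orbifold) cohomology $H$, parametrized by $\tau=\sum\tau^a\phi_a\in H$.
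Where the products converge, $H$ is a Frobenius manifold, and one has
the compatible equations
\begin{equation}\label{eq:qde}
 z\frac{\partial f}{\partial z}=\Bigl(\frac1z\,\mathrm{Eu}\star_\tau-\mu\Bigr)f,
 \qquad
 z\frac{\partial f}{\partial\tau^a}=-\phi_a\star_\tau f .
\end{equation}
Here $\mathrm{Eu}$ is the Euler vector field and $\mu$ is the grading
operator. If $\star_\tau$ is semisimple, the irregular singularity
$z=0$ singles out a basis of solutions, the \emph{asymptotic basis},
whose Gram matrix is the Stokes matrix $S$. The regular singularity
$z=\infty$ and the Gamma class assign a solution $\fs(V)$ to each
class $V\in K(\scY)$. We recall both constructions in
Section~\ref{sec:stokes}.

The following conjecture is due to Dubrovin \cite{Dubrovin}.
The assertion on $\fs(\scE_i)$ is the Gamma conjecture II of Galkin,
Golyshev and Iritani \cite{GGI}. As in \cite{Bayer,Ueda}, we do not
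assume that $\scY$ is Fano.

\begin{conjecture}\label{conj}
The quantum cohomology of $\scY$ is generically semisimple if and only
if $D^b\coh(\scY)$ has a full exceptional collection. In that case
there is a full exceptional collection $(\scE_i)$ for which
$(\fs(\scE_i))$ is the asymptotic basis. In particular,
\[
 S_{ij}=\chi(\scE_i,\scE_j)=\sum_k(-1)^k\dim\Ext^k(\scE_i,\scE_j).
\]
\end{conjecture}

\begin{definition}
A sequence $(\scE_i)$ in a triangulated category is an
\emph{exceptional collection} if $\Ext^*(\scE_i,\scE_i)=\bC$ and
$\Ext^*(\scE_i,\scE_j)=0$ for $i>j$. It is \emph{full} if it generates
the category.
\end{definition}

Ueda \cite{Ueda} proved the formula for $S$ for Grassmannians, by
showing that their Stokes matrices are exterior powers of those of
projective spaces. The refined statement has since been proved for
Grassmannians \cite{GGI,CDG}, and for other Fano varieties including
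toric ones \cite{FZ}, quadrics \cite{HK}, del Pezzo surfaces \cite{HKLS}
and Milnor hypersurfaces \cite{HKLSo}.

Write $X^{(n)}=[X^n/\frakS_n]$ for the symmetric product orbifold and,
if $X$ is a surface, $X^{[n]}$ for the Hilbert scheme of $n$ points.
Our main result, which contains Ueda's theorem as the case $n=1$, is:

\begin{theorem}\label{th:main}
Let $X$ be a Grassmannian or a smooth projective rational surface, and
let $n\ge1$. Let $\scY=X^{(n)}$ or, if $X$ is a surface, $\scY=X^{[n]}$.
Then the big quantum cohomology of $\scY$ converges and is generically
semisimple, and Conjecture~\ref{conj} holds for $\scY$.
\end{theorem}

Theorem~\ref{th:identity} gives the Stokes matrices explicitly.
The class of surfaces cannot be enlarged. Indeed, suppose that the
quantum cohomology of $X^{[n]}$ is semisimple. Then $\pt\star\pt\neq0$,
so $X^{[n]}$ is uniruled and $X$ has no pluricanonical forms. Also
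$b_1(X)=b_1(X^{[n]})=0$ by \cite{HMT}, so $X$ is rational.
Conjecture~\ref{conj} remains open for general $\scY$.

The proof compares the two sides of the conjecture on $X^{(n)}$.
On the quantum side, the main point is the crepant resolution conjecture
for $X^{[n]}$ and $X^{(n)}$ (Theorem~\ref{th:crc}). It is known for
$X=\bC^2$ \cite{OP1,OP2,BG,PT}. Nesterov proved it for three-point
invariants when $X$ is a toric del Pezzo surface \cite{N1}, and for
exceptional curve classes on any surface \cite{N2}. We need all
insertions and curve classes, convergence, and compatibility with $\fs$.
We obtain them by showing that the equivariant solutions of
\eqref{eq:qde} are determined by their local counterparts and by
equivariant $K$-theory. This builds on the shift operators of
\cite{OP2,I3} and on Givental's method of recovering solutions from
their poles \cite{Givental}. One-dimensional torus orbits are not
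required to be isolated, and on $X^{[n]}$ they are not in general.

On the derived side, we use the equivalence of Bridgeland--King--Reid
and Haiman \cite{BKR,Haiman}, and the exceptional collections of Elagin
and Krug--Sosna \cite{Elagin,KS}.

\section{Stokes matrix of a rational surface}\label{sec:stokes}

Put $\ii=\sqrt{-1}$. Our spaces have the form $\scY=[M/G]$ with $G$
finite, possibly trivial. Thus $H=(\bigoplus_{h\in G}H^*(M^h))^G$, with
the pairing $(\alpha,\beta)=|G|^{-1}\sum_h\int_{M^h}\alpha_h\beta_{h^{-1}}$.
Let $\mathbf L$ be the standard fundamental solution in the
$\tau$-directions, given by two-point descendant invariants.
Following \cite{I2}, put
\[
 \fs(V)=(2\pi)^{-\dim\scY/2}\,\mathbf L\,z^{-\mu}z^{c_1}
 \bigl(\widehat\Gamma\cdot\Ch(V)\bigr).
\]
On $M^h$ we have $\widehat\Gamma=\prod\Gamma(1-\theta+x)$, where $x$
runs over the Chern roots of $TM$ and $e^{2\pi\ii\theta}$,
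$0\le\theta<1$, is the corresponding eigenvalue of $h$. Likewise
$\Ch(V)=\sum e^{2\pi\ii(x-\theta)}$, summed over the Chern roots of $V$.
The Riemann--Roch theorem gives
\begin{equation}\label{eq:pairing}
 [\fs(V),\fs(V'))=\chi(V,V'),\qquad\text{where }
 [f,f')=\bigl(f(e^{-\pi\ii}z),f'(z)\bigr).
\end{equation}

At a semisimple point, let $\Psi_i$ be the idempotents, rescaled to
norm one, and let $u_i$ be the corresponding eigenvalues of
$\mathrm{Eu}\star$. A phase $\phi$ is \emph{admissible} if
$e^{\ii\phi}$ is not parallel to any nonzero $u_i-u_j$. By
\cite[Proposition 2.5.1]{GGI}, even if some $u_i$ coincide, there are
unique solutions $f_i$ of \eqref{eq:qde} near this point with
\[
 e^{u_i/z}f_i\to\Psi_i\qquad
 (z\to0,\ |\arg z-\phi|<\pi/2+\epsilon).
\]
Ordered so that $\Imag(e^{-\ii\phi}u_i)$ is non-increasing, they form
the asymptotic basis, and $S_{ij}=[f_i,f_j)$. The signs of the $\Psi_i$
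are arbitrary. The solution $f_i$ is a Laplace integral along the ray
$u_i+\bR_{\ge0}e^{\ii\phi}$, and it changes by a mutation when another
eigenvalue crosses this ray \cite[Sections 2 and 4]{GGI}.

\begin{lemma}[cf.\ {\cite[Remark 4.6.3]{GGI}}]\label{lem:transport}
Suppose that the asymptotic basis comes from a full exceptional
collection for one semisimple point and one admissible phase. Then the
same holds for all of them, on any connected analytic continuation of
the quantum product.
\end{lemma}

\begin{proof}
The locus where the $u_i$ are distinct is connected and dense. So any
two asymptotic bases differ by signs, mutations, and transpositions of
adjacent mutually orthogonal vectors. Such a transposition is itself a
mutation. Signs and mutations lift to full exceptional collections.
\end{proof}

For Grassmannians, Conjecture~\ref{conj} holds at the semisimple point
$\tau=0$ by \cite[Theorem 6.1.1]{GGI}. We now settle the other case of
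Theorem~\ref{th:main} with $n=1$. The behaviour of exceptional curves
used below goes back to \cite{Bayer,MX}, and the rotation argument to
the treatment of projective spaces in \cite{GGI}.

\begin{proposition}\label{prop:surface}
Theorem~\ref{th:main} holds for $n=1$ and every rational surface $X$.
\end{proposition}

\begin{proof}
Let $X_k$ be the blowup of $\bP^2$ at $k$ general points, with line
class $\ell$ and exceptional curves $E_i$. Put
\[
 \mathcal B=(\scO_{E_1}(-1),\dots,\scO_{E_k}(-1),\scO,\scO(\ell),\scO(2\ell)).
\]
For del Pezzo surfaces the conjecture holds \cite{HKLS}, and all full
exceptional collections are related by mutations and shifts \cite{KO}.
This also covers $\bF_{2e}$, which deforms to $\bP^1\times\bP^1$
together with its standard collection of line bundles. Any remaining
$X$ is an iterated blowup of some $\bF_{2e+1}$. It deforms to some
$X_k$, and the classes of its collection given by Orlov's blowup
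formula become a mutation of $\mathcal B$. Hence it suffices to show
that $\mathcal B$ is a mutation of an asymptotic basis of $X_k$ for
$k\ge3$.

The surface $X_k$ is deformation equivalent to a toric blowup of
$\bP^2$, so its potential converges near a large radius limit
\cite{I1}. The set of $\tau\in H^2$ near which it converges absolutely
is convex. Write $\tau=\ell\log q-\sum E_i\log x_i$. Within this set we
can fix distinct $x_i$ with $\arg x_i=-\pi/2$ and let $q\to0$.
We take $\phi=0$.

At $q=0$, the only quantum correction is $E_i\star E_i=x_iE_i-\pt$.
Thus $c_1\star$ has the simple eigenvalues $u_i=e^{\pi\ii}x_i$, and a
nilpotent Jordan block of size three with kernel $\bC\,\pt$. Since
$(c_1\star\pt,\pt)=3q+O(q^2)$, the last three eigenvalues are
asymptotic to the three values of $3q^{1/3}$. So the product is
semisimple for small $q\ne0$.

For $i\le k$, the ray from $u_i$ meets no other eigenvalue when $|q|$
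is small. Hence $f_i$ is holomorphic at $q=0$, and the class $V$ with
$f_i=\fs(V)$ can be read off there. At $q=0$ we have
\[
 \fs(\scO_{E_i}(-1))=\ii\Bigl(e^{-u_i/z}E_i+
 \frac{\pt}{z}\int_{u_i/z}^\infty e^{-v}\frac{dv}v\Bigr),
\]
because both sides solve the first equation in \eqref{eq:qde} and have
the same leading terms at $z=\infty$. Therefore
$f_i=\pm\fs(\scO_{E_i}(-1))$.

By semiorthogonality, the last three solutions come from classes
$V_1,V_2,V_3$ in $K(\bP^2)\otimes\bC$. Start from $q>0$ and increase
$\arg q$ by $2\pi$. The small eigenvalues near the angles $-2\pi/3$ and
$0$ move to those near $0$ and $2\pi/3$, and their rays meet no other
eigenvalue on the way. The monodromy of $\fs$ is the tensor product
with $\scO(\pm\ell)$. Up to signs, it follows that
$V_{j+1}=V_j\otimes\scO(\eta\ell)$ for some $\eta=\pm1$.

The class $W=V_1^\vee\otimes V_1$ is self-dual, so
$\ch W=w_0+w_2\,\pt$ and $\chi(W(j\ell))=w_0(j+1)(j+2)/2+w_2$.
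This equals $1$ for $j=0$ and vanishes for $j=-\eta,-2\eta$.
Hence $\eta=1$ and $W=1$, so that $\ch V_1=\pm e^{a\ell}$ for some
$a\in\bC$.

In particular $S$ is integral, so the lattice spanned by the asymptotic
basis does not depend on $\tau$. The Gromov--Witten invariants are
preserved by the Cremona involution, which sends $E_1$ to
$\ell-E_2-E_3$ \cite{GP}. The lattice contains the classes with Chern
characters $E_i-\frac12\pt$, so it also contains the one with Chern
character $\ell-\frac32\pt$. Thus $e^{-a\ell}(\ell-\frac32\pt)$ comes
from $K(\bP^2)$, which forces $a\in\bZ$. The asymptotic basis is then a
mutation of $\mathcal B$.
\end{proof}

\section{Solutions from equivariant $K$-theory}\label{sec:equivariant}

In this section $X$ is a Grassmannian or a toric surface, and $\scY$ is
as in Theorem~\ref{th:main}. Let $T=\bC^\times$ be a generic subgroup
of the torus acting on $X$, so that $M^T$ is finite. We work
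$T$-equivariantly, with equivariant parameter $\lambda$, and put
$s=\lambda/z$ and $t=e^{2\pi\ii s}$. Unless stated otherwise,
$\lambda=1$. Then $H$ is the space of $G$-invariant functions on pairs
$(p,h)$ with $p\in M^T$ and $h\in G_p$.

Let $D$ be an equivariant ample class on $X$, and also the class that
it induces on $\scY$. On $X^{[n]}$, let $\delta$ be the first Chern
class of the tautological bundle $\scO^{[n]}$, and choose $D$ so that
$D+\delta$ is ample. We weight a curve class $\beta$ by
$Q^{D\cdot\beta}y^{\delta\cdot\beta}$, and work with formal series in
$Q/y$, $y$ and $\tau$. On $X^{(n)}$ we put $\delta=0$ and omit $y$.
Then $\mathbf L=L\,Q^{-sD}y^{-s\delta}$, where
\[
 (L\alpha,\alpha')=(\alpha,\alpha')+\sum_{\beta,k}
 \frac{Q^{D\cdot\beta}y^{\delta\cdot\beta}}{k!}
 \Bigl\langle\frac{\alpha}{-z-\psi},\tau,\dots,\tau,\alpha'
 \Bigr\rangle_{0,k+2,\beta}.
\]
The inverse of $L(z)$ is the adjoint of $L(-z)$, and
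$L^{-1}1=1+s\tau+O(s^2)$. By localization, the coefficients of $L$ are
rational in $s$, and $L=1$ at $s=0$. Their poles come from tangent
weights of invariant curves. These have the form $w/d$, with $w$ a
tangent weight of $M$ and $d\in|G|^{-1}\bZ_{>0}$. So the poles lie in
$\Sigma=\frac1m\bZ\setminus\{0\}$, for a fixed sufficiently divisible
integer $m$.

By the Bia\l ynicki-Birula decomposition, $K_T(\scY)\otimes\bC$ is a
free $\bC[t^{\pm1}]$-module. Choose a basis $V_j$, and let $A(t)$ be
the matrix of the traces of $th^{-1}$ on $V_j|_p$. Let
$\mathbf\Gamma$ be the diagonal matrix whose entry at $(p,h)$ is
\[
 \prod(2\pi)^{-1/2}z^{1/2-\theta+ws}\,\Gamma(1-\theta+ws).
\]
The product is over the eigenlines in $T_pM$, on which $T$ has weight
$w$ and $h$ has eigenvalue $e^{2\pi\ii\theta}$. The equivariant
solutions $\fs(V_j)$ are the columns of
\[
 Z=L\,Q^{-sD}y^{-sδ}\,\mathbf\Gamma A .
\]
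Near $s=s_0$ we expand $Q^{-sD}=Q^{-s_0D}e^{-(s-s_0)D\log Q}$, and
similarly for $y$. We call a series \emph{regular} at $s_0$ if the
coefficient of each monomial in $Q,y,\tau,\log Q,\log y$ is
holomorphic there.

\begin{lemma}\label{lem:regular}
$Z$ and $Z^{-1}$ are regular at every $s_0\in\Sigma$.
\end{lemma}

\begin{proof}
We use a fractional version of the shift operator of \cite{I3}.
Let $b$ be the denominator of $s_0$. Put $g=e^{2\pi\ii s_0}\in T$,
$\epsilon=s-s_0$ and $\lambda'=\lambda-s_0z=\epsilon z$.
Let $\widehat\scY\to\bP(1,b)$ be the bundle with fiber $\scY$ associated
with the $T$-bundle of degree $s_0$. The base has an ordinary point $0$
and a point $\infty$ with stabilizer $\bZ/b$. A finite cover of
$T\times\bC^\times$ acts on $\widehat\scY$, rotating the base with
weight $z$ at $0$. It acts on the fibers over $0$ and $\infty$ with
parameters $\lambda$ and $\lambda'$. Sections meet the second fiber in
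sectors with cohomology
\[
 H'=\Bigl(\bigoplus_hH_T^*(M^{hg^{-1}})\Bigr)^G,
\]
a free module over $\bC[\lambda']$.

Consider genus-zero stable maps to $\widehat\scY$ of degree one over
the base. Insert an equivariant class $\alpha$ in the fiber over $0$,
a class $\alpha'$ in the sectors dual to $H'$, and any number of copies
of the class induced by $\tau$. Let $\langle\alpha,\alpha'\rangle$ be
the generating function. Its coefficients are polynomials in $\lambda$
and $z$, since the moduli spaces are proper.

We compute it by virtual localization \cite{Liu}. A fixed map consists
of vertical curves over $0$ and $\infty$, and a horizontal component
through some $p\in M^T$ with monodromy $h$ about $0$. On this component
$D$ and $\delta$ have degrees $s_0D|_p$ and $s_0\delta|_p$.
Take an eigenline $(w,\theta)$ in $T_pM$ and a coordinate $x$ on the
base. The corresponding line bundle has the rational sections
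$x^{\theta+c}$, $c\in\bZ$, of weights $w\lambda-(\theta+c)z$. Such a
section is regular at $0$ if $c\ge0$, and at $\infty$ if
$\theta+c\le ws_0$. Write $ws_0-\theta=k-\theta'$ with $k\in\bZ$ and
$0\le\theta'<1$. Then the Euler class of $H^0-H^1$ is
\begin{equation}\label{eq:edge}
 z^k\,\frac{\Gamma(1-\theta+ws)}{\Gamma(1-\theta'+w\epsilon)},
\end{equation}
multiplied by $w\lambda'$ if $\theta'=0$. The lines with $\theta'=0$
span $T_pM^{hg^{-1}}$. Let $P$ be the diagonal matrix formed by the
products of the factors \eqref{eq:edge}. Up to nonzero constants
depending only on the sector, we obtain
\[
 \langle\alpha,\alpha'\rangle=
 \bigl(Q^{s_0D}y^{s_0\delta}P^{-1}L^{-1}\alpha,\ L'\alpha'\bigr)',
\]
where $(\ ,\ )'$ is the Poincar\'e pairing between $H'$ and the dual
sectors, written as a sum over fixed points. Here $L^{-1}$ and $L'$
are the contributions of the vertical curves. The series $L'$ has
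constant term $1$. Its coefficients are proper push-forwards involving
$(-z-\psi)^{-1}$, so they have no pole at $\lambda'=0$.

By Poincar\'e duality, the coefficients of
$Q^{s_0D}y^{s_0\delta}P^{-1}L^{-1}\alpha$ are restrictions to the fixed
points of elements of the completion $\widehat H'$ of $H'$ at
$\epsilon=0$. By \eqref{eq:edge}, $\mathbf\Gamma=P\,\mathbf\Gamma'$,
where $\mathbf\Gamma'$ is defined like $\mathbf\Gamma$ with
$(\theta',\epsilon)$ in place of $(\theta,s)$. This is the restriction
of an invertible characteristic class in $\widehat H'$. So the
coefficients of $\mathbf\Gamma^{-1}Q^{sD}y^{s\delta}L^{-1}\alpha$ also
come from $\widehat H'$. By the localization theorem in $K$-theory and
the Chern character, the columns of $A(ge^{2\pi\ii\epsilon})$ form a
$\bC[[\epsilon]]$-basis of $\widehat H'$. Hence $Z^{-1}$ is regular at
$s_0$.

Finally, the equivariant form of \eqref{eq:pairing} says that the
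columns of $Z(e^{-\pi\ii}z)$ and $Z(z)$ pair to Laurent polynomials in
$t$. Since $Z^{-1}$ is regular at $-s_0$, it follows that $Z$ is
regular at $s_0$.
\end{proof}

A fixed point of the coarse symmetric product is a cycle
$F=\sum n_vv$ with $v\in X^T$. Its \emph{local model} $\scY_F$ is
$\prod_v(T_vX)^{(n_v)}$ or $\prod_v(T_vX)^{[n_v]}$, respectively.
We have $H=\bigoplus_FH(\scY_F)$, and $D$ is a scalar on each summand.
Let $L_\loc(\sigma)$, $\sigma\in H$, be the direct sum of the operators
$L$ of the local models. Fixed stable maps of $D$-degree zero lie over
the points $F$, so that $L|_{Q=0}=L_\loc(\tau)$.

\begin{lemma}\label{lem:R}
There is a formal change of variables $\sigma=\tau+O(Q)$ such that
$R=L(\tau)L_\loc(\sigma)^{-1}$ has the following properties:
\begin{itemize}
\item[$(*)$] $R=1+O(Q)$, $R|_{s=0}=1$, and each coefficient of $R$ is a
rational function of $s$, finite at $s=\infty$, with poles only in
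$\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Only the behaviour at $z=0$ needs proof. At the origin of the
parameters the ring $H$ is semisimple; for $X^{(n)}$ the idempotents
are written down in the proof of Proposition~\ref{prop:fock}.
So the flat connection splits over $\bC[[z]]$ into connections of rank
one. As in \cite{Givental}, the Laurent expansion of $L$ at $z=0$
therefore factors as $R'e^{-U/z}C$. Here $R'$ is an invertible power
series in $z$, and $C$ is independent of the parameters. The matrix $U$
is diagonal, its entries are canonical coordinates, and it vanishes at
the origin. Setting $Q=0$ gives such a factorization of $L_\loc$, with
the same $C$. Define $\sigma$ by $U|_{Q=0}(\sigma)=U(\tau)$. Then the
exponential factors cancel in $R$.
\end{proof}

We now use $\sigma$ as the coordinate, and put
$\Phi=L_\loc(\sigma)y^{-s\delta}\mathbf\Gamma$. This matrix commutes
with $D$. We have $Z=R\Phi Q^{-sD}A$, and
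\begin{equation}\label{eq:recover}
 \tau=\sigma-(\partial_sR)|_{s=0}1,\qquad
 \phi_a\star=-z\,\partial_{\tau^a}(R\Phi)\,(R\Phi)^{-1}.
\end{equation}

Since $\bC[t^{\pm1}]$ is a principal ideal domain, a change of the
basis $V_j$ makes $A$ triangular for any given order of its rows.
So for each sign there is a basis in which $A=(1+B_\pm)A_\pm$, where
$A_\pm$ commutes with $D$, $B_+$ strictly lowers the eigenvalue of $D$,
and $B_-$ strictly raises it. These matrices are rational in $t$.
By the localization theorem, we may assume that their poles in
$\bC^\times$ are $m$-th roots of unity. For $s_0\in\Sigma$ put
\[
 J_{s_0}=Q^{-s_0D}\,\Phi B_\pm\Phi^{-1}\,Q^{s_0D},
\]
where $\pm$ is the sign of $s_0$. Then $J_{s_0}=O(Q^{|s_0|})$.
Let $\Pol_{s_0}$ denote the polar part at $s_0$, and let
$\Delta_{s_0}$ be the annulus $1/(4m)\le|s-s_0|\le1/(3m)$.

\begin{proposition}\label{prop:RH}
\begin{enumerate}
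\item The series $\widehat R=R(\infty)^{-1}R$, where
$R(\infty)=R|_{s=\infty}$, is the unique solution of
\begin{equation}\label{eq:RH}
 \widehat R=1-\sum_{s_0\in\Sigma}\Pol_{s_0}(\widehat RJ_{s_0}).
\end{equation}
Moreover, $R$ is the only series satisfying $(*)$ for which
$(R\Phi Q^{-sD}A)^{\pm1}$ are regular on $\Sigma$.
\item Suppose that $\Phi$ converges and continues analytically to a
domain of parameters $(\log y,\sigma)$, with
$\|\Phi^{\pm1}\|\le C^{|s|}$ on all the annuli $\Delta_{s_0}$.
Then the coefficients of the powers of $Q$ in $R$ continue to this
domain. The series $R$ converges uniformly for small $Q$ and for $s$
outside the discs $|s-s_0|<1/(4m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Expand $ZQ^{sD}$ at $s_0$ and keep the terms free of $\log Q$.
The result is $R(1+J_{s_0})\Phi A_\pm$. By Lemma~\ref{lem:regular},
this matrix and its inverse are regular. Taking the coefficients of
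$Q^0$, we see that $(\Phi A_\pm)^{\pm1}$ are regular. Hence
$R(1+J_{s_0})$ is regular, that is,
$\Pol_{s_0}\widehat R=-\Pol_{s_0}(\widehat RJ_{s_0})$.
Partial fractions now give \eqref{eq:RH}.

Since $J_{s_0}=O(Q^{|s_0|})$, equation \eqref{eq:RH} determines
$\widehat R$ recursively. The coefficient of each power of $Q$ is a
finite sum of iterated contour integrals. Finally,
$R=\widehat R(0)^{-1}\widehat R$. We have used only $(*)$ and
regularity, so the last assertion follows.

(2) The contour integrals give the analytic continuation of the
coefficients. By periodicity, $B_\pm$ is bounded on the annuli.
So $\|J_{s_0}\|\le(C'|Q|)^{|s_0|}$ on $\Delta_{s_0}$ for some $C'$.
By Cauchy's estimates, the supremum of $\|\Pol_{s_0}f\|$ on
$|s-s_0|\ge1/(4m)$ is at most a fixed multiple of the supremum of
$\|f\|$ on $\Delta_{s_0}$. For small $Q$, the sum in \eqref{eq:RH} is
therefore an operator of norm less than $1/3$ on bounded holomorphic
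functions outside the discs. Its Neumann series converges uniformly,
and $\widehat R(0)$ is invertible.
\end{proof}

\section{Stokes matrix from the crepant resolution conjecture}

For a surface $X$, let
$\FM\colon D^b\coh(X^{[n]})\to D^b\coh(X^{(n)})$ be the equivalence
whose kernel is the structure sheaf of the isospectral Hilbert scheme
\cite{BKR,Haiman}. Let $\sfC$ be the graded isomorphism from
$H(X^{[n]})$ to $H(X^{(n)})$ given by the Nakajima basis
\cite{Nakajima}. A creation operator of weight $k$ corresponds to a
$k$-cycle, with the powers of $\ii$ normalized as in \cite{PT}.
Both maps exist equivariantly and in smooth families. After
localization they become direct sums of the corresponding maps for the
local models.

The following results concern the equivariant theory of $\bC^2$.

\begin{theorem}\label{th:local}
\begin{enumerate}
\item \textup{(Okounkov--Pandharipande \cite{OP1})} Small quantum
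multiplication by $\delta$ on $(\bC^2)^{[n]}$ is rational in $y$, and
holomorphic for $|y|<1$ and at $y=-1$. Its eigenvalues are distinct for
generic $y$ and generic torus weights.
\item \textup{(Bryan--Graber \cite{BG})} The genus-zero correlators of
$(\bC^2)^{[n]}$ are rational in $y$ and regular at $y=-1$. Under
$\sfC$, their values there are the correlators of $(\bC^2)^{(n)}$.
\item \textup{(\cite[Theorem 4]{OP2}, \cite[Theorem 4]{PT})} Under
$\sfC$, the continuation of $\fs(V)$ along the negative real axis to
$y=e^{-\pi\ii}$ is $\fs(\FM(V))$.
\end{enumerate}
\end{theorem}

By the product formula \cite{Behrend,AJT}, statements (2) and (3) hold
for the local models $\scY_F$ as well.

\begin{lemma}\label{lem:bound}
Let $X$ be toric and $\scY=X^{[n]}$. There are $r>0$ and a path $\gamma$
from $-r$ to $-1$, close to the real axis, such that the hypothesis of
Proposition~\ref{prop:RH}(2) holds for small $\sigma$ and for $y$ near
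$\{|y|=r\}\cup\gamma$, with $\arg y$ bounded.
\end{lemma}

\begin{proof}
We first show that the big quantum product of $\scY_F$ converges.
Give each factor its own variable $y_v$ and divisor $\delta_v$.
Take $\xi=\sum a_v\delta_v$ with generic $a_v$, and put
$\partial_\xi=\sum a_vy_v\partial_{y_v}$. At $\sigma=0$ and $y_v=y$,
the operator $\xi\star$ has distinct eigenvalues for all but finitely
many $y$. Near such a point, $\phi_a\star$ is the polynomial in
$\xi\star$ which sends $1$ to $\phi_a$. This is a holomorphic function
$P_a(\xi\star)$ of the matrix $\xi\star$. Flatness gives
\[
 \partial_{\sigma^a}(\xi\star)=\partial_\xi P_a(\xi\star).
\]
The Cauchy--Kovalevskaya theorem, applied to one $\sigma^a$ at a time,
gives convergence in $\sigma$, locally uniformly in $y$ outside a
finite set. We choose $\gamma$ to avoid this set, except possibly at
its end point. The Taylor coefficients in $\sigma$ are regular at $y=0$
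and at $y=-1$. The maximum principle on small circles extends the
convergence to these two points.

Next we estimate $\Phi$. Write $L_\loc(0)=\sum L_ky^k$ and
$\delta\star=\sum M_jy^j$. Then
\[
 (k+s\,\mathrm{ad}\,\delta)L_k=-s\sum_{j\ge1}M_jL_{k-j}.
\]
The eigenvalues $c$ of $\mathrm{ad}\,\delta$ are integers, and we may
assume that the nonzero ones divide $m$. So $|j+sc|\ge1/(4m)$ on the
annuli for all $j\ge1$. Induction on $k$, and comparison of the product
below with binomial coefficients, give
\[
 \|L_k\|\le C_1^k\prod_c\prod_{j=1}^k
 \Bigl(1+\frac{C_1|s|}{|j+sc|}\Bigr)\le C_2^{k+|s|}.
\]
Thus $\|L_\loc(0)\|\le C^{|s|}$ for $|y|\le r$, if $r$ is small.
The differential equations in $\log y$ and $\sigma$ have coefficients
of size $O(|s|)$, so Gronwall's inequality extends this bound along
$\gamma$ and to small $\sigma$. The inverse of $L_\loc$ is its adjoint
at $-s$. The bound for $y^{\pm s\delta}$ is clear, and that for
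$\mathbf\Gamma^{\pm1}$ follows from Stirling's formula and the
reflection formula, because $z=1/s$.
\end{proof}

The next theorem concerns the non-equivariant theories.

\begin{theorem}\label{th:crc}
Let $X$ be a rational surface. The big quantum products of $X^{[n]}$
and $X^{(n)}$ converge. For small $Q$ and $\tau$, the former continues
analytically along $\gamma$ to $y=e^{-\pi\ii}$. There $\sfC$ identifies
it with the latter, and identifies $\fs(V)$ with $\fs(\FM(V))$ for all
$V\in K(X^{[n]})$.
\end{theorem}

\begin{proof}
Every rational surface is deformation equivalent to a toric one.
So we may assume that $X$ is toric; in general, $D$ denotes the class
transported from the toric surface.

First let $\lambda=1$. By Lemma~\ref{lem:bound},
Proposition~\ref{prop:RH}(2), formula \eqref{eq:recover} and the
implicit function theorem, the product of $X^{[n]}$ is holomorphic for
small $Q,\tau$ and for $y$ near $\{|y|=r\}\cup\gamma$. The coefficient
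of each power of $Q/y$ is a power series in $y$, which converges for
$|y|\le r$ by the contour integral formulas. The maximum principle
then gives convergence of the original series.

At $y=e^{-\pi\ii}$, identify the two cohomology groups by $\sfC$, and
take bases of the two $K$-groups which correspond under $\FM$. Mark
the matrices for $X^{[n]}$ by a tilde. Then $\widetilde A=\Theta A$,
where $\Theta(t)$ is the direct sum of the inverses of the local
Fourier--Mukai transformations. Theorem~\ref{th:local} says that
$\widetilde\Phi\Theta=\Phi$. Since $\Theta$ commutes with $D$, we may
take $\widetilde B_\pm=\Theta B_\pm\Theta^{-1}$. Hence
$\widetilde J_{s_0}=J_{s_0}$ for all $s_0$, and \eqref{eq:RH} gives
$\widetilde R=R$. By \eqref{eq:recover}, the coordinates $\tau$ and the
quantum products agree.

We now pass to $\lambda=0$, using homogeneous bases over
$\bC[\lambda]$. By homogeneity and the divisor equation, the
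convergence and the equality of products hold for $\lambda$ near $1$.
Write $\tau=\tau_2+\tau'$, where $\tau_2$ comes from $H^2(X)$ and
$\tau'$ lies in a complement. The coefficient of $Q^a(\tau')^b$ in a
structure constant is a polynomial in $\lambda$ and a Laurent
polynomial in the coordinates of $e^{\tau_2}$. Its degree is
$O(1+a+|b|)$, since $c_1(X^{[n]})$ also comes from $H^2(X)$.
By the Bernstein--Walsh inequality, a Laurent polynomial of degree $k$
which is bounded by $1$ on a fixed ball has coefficients at most $C^k$.
So after shrinking the ranges of $Q$ and $\tau$, everything converges
absolutely for $|\lambda|\le2$, and the products agree there.

It remains to compare the solutions at $\lambda=0$. In either theory,
\[
 \fs(V)=(1+O(Q))\,Q^{-D/z}\,\fs_0(V),
\]
where $\fs_0$ is formed from $L|_{Q=0}$. The factor $1+O(Q)$ is
determined by $D\star$ through the differential equation in $Q$, whose
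residue is nilpotent at $\lambda=0$. So it is the same in both theories.
For fixed $z$, the solutions $\fs_0(V)$ and $\fs_0(\FM(V))$ are
holomorphic in $\lambda$ near $0$. They agree for $\lambda\ne0$ by
Theorem~\ref{th:local}(3), hence also for $\lambda=0$. Every class $V$
has an equivariant lift, so the proof is complete.
\end{proof}

We next solve \eqref{eq:qde} for $X^{(n)}$ at the points
$\tau^{(n)}=\sum_j\mathrm{pr}_j^*\tau$, where $\tau\in H(X)$.
The cohomology of $(X^n)^h$ is a tensor product of copies of $H(X)$,
one for each cycle $c$ of $h$. For a function $f(z)$ with values in
$\mathrm{End}\,H(X)$, let $\sfF(f)$ be the operator on $H(X^{(n)})$
which acts on this summand by $\bigotimes_cf(z/|c|)$.

Let $N=\dim H(X)$, and let $\rho=(\rho^1,\dots,\rho^N)$ be a tuple of
partitions of sizes $n_i$, with $\sum n_i=n$. We identify $\rho^i$ with
an irreducible representation of $\frakS_{n_i}$, with character
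$\chi^{\rho^i}$. For $H(X)$-valued functions $f_1(z),\dots,f_N(z)$,
define $f_\rho\in H(X^{(n)})$ by its components
\begin{equation}\label{eq:frho}
 (f_\rho)_h=\sum_a\chi^\rho_a(h)\bigotimes_cf_{a(c)}(z/|c|),
 \qquad
 \chi^\rho_a(h)=\prod_i\chi^{\rho^i}\bigl(h|_{a^{-1}(i)}\bigr).
\end{equation}
Here $a$ runs over the $h$-invariant maps
$\{1,\dots,n\}\to\{1,\dots,N\}$ with fibers of sizes $n_i$. By the
orthogonality of characters, an orthonormal basis of $H(X)$ yields an
orthonormal basis of $H(X^{(n)})$. For objects $V_1,\dots,V_N$ on $X$,
put
\[
 V_\rho=\Ind_{\frakS_{n_1}\times\dots\times\frakS_{n_N}}^{\frakS_n}
 \bigl((V_1^{\boxtimes n_1}\otimes\rho^1)\boxtimes\dots\boxtimes
 (V_N^{\boxtimes n_N}\otimes\rho^N)\bigr).
\]

\begin{proposition}\label{prop:fock}
Let $X$ be a Grassmannian with $Q=1$ and $\tau=0$, or a rational surface
with $Q$ and $\tau$ small. At the point $\tau^{(n)}$:
\begin{enumerate}
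\item If $f_i=\fs(V_i)$, then $\fs(V_\rho)=f_\rho$.
\item If $\star_\tau$ is semisimple with normalized idempotents
$\Psi_i$, then $\star_{\tau^{(n)}}$ is semisimple with normalized
idempotents $\Psi_\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
A surface may be assumed toric. We start equivariantly, and mark the
matrices of Section~\ref{sec:equivariant} for $n=1$ by the subscript $X$.

(1) Gauss's multiplication formula gives
\[
 \prod_{j=0}^{k-1}\frac{z^{1/2-j/k+ws}}{\sqrt{2\pi}}\,
 \Gamma\Bigl(1-\frac jk+ws\Bigr)
 =\frac{(z/k)^{1/2+kws}}{\sqrt{2\pi}}\,\Gamma(1+kws),
\]
so $\mathbf\Gamma=\sfF(\mathbf\Gamma_X)$. The class $\sigma^{(n)}$ is a
multiple of the unit on each local model. Thus
$L_\loc(\sigma^{(n)})=\sfF(e^{-s\sigma})$ and
$\Phi(\sigma^{(n)})=\sfF(\Phi_X(\sigma))$. In the same way,
$Q^{-sD}=\sfF(Q^{-sD})$.

The trace of a $k$-cycle on $V^{\otimes k}$ is the $k$-th Adams
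operation of $V$, which replaces $t$ by $t^k$, that is, $z$ by $z/k$.
Hence the character of $V_\rho$ is obtained from those of the $V_i$ by
\eqref{eq:frho}. If the $V_i$ are the structure sheaves of the closures
of the Bia\l ynicki-Birula cells, then the $V_\rho$ form a basis of
$K_T(X^{(n)})$, by the corresponding filtration of $X^n$.
So we may take $A=\sfF(A_X)$.

It follows that $\sfF(R_X)\Phi Q^{-sD}A=\sfF(Z_X)$. This matrix and its
inverse are regular by Lemma~\ref{lem:regular} for $X$, and $\sfF(R_X)$
satisfies $(*)$. Proposition~\ref{prop:RH}(1) gives
$R(\sigma^{(n)})=\sfF(R_X(\sigma))$, and hence $L=\sfF(L_X)$.
By \eqref{eq:recover}, the parameter corresponding to $\sigma^{(n)}$ is
$\tau^{(n)}$. This proves (1) for $\lambda=1$. The divisor equation
separates the curve classes, so homogeneity gives it for all $\lambda$,
including $\lambda=0$.

(2) Setting $z=0$ in \eqref{eq:recover} gives
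\[
 \phi_a\star=R(\infty)\,(\partial_{\tau^a}\sigma\star_\loc)\,R(\infty)^{-1}.
\]
At $\sigma^{(n)}$ the local product is the Chen--Ruan product.
On $(T_vX)^{(k)}$ it is
$1_h\cdot1_{h'}=e_v^{(|h|+|h'|-|hh'|)/2}1_{hh'}$, where $e_v$ is the
Euler class of $T_vX$ and $|h|$ is $k$ minus the number of cycles of
$h$. So the elements $e_v^{-|h|/2}1_h$ multiply as in the group
algebra. By the formula for central idempotents, the normalized local
idempotents are the vectors $\Psi^0_\rho$, where
$\Psi^0_v=e_v^{1/2}1_v$.

The orthogonal matrix $R_X(\infty)$ sends the $\Psi^0_v$ to the
normalized idempotents $\Psi_v$ of $X$. Since $R=\sfF(R_X)$, we have
$R(\infty)\Psi^0_\rho=\Psi_\rho$. So every $\phi_a\star$ is diagonal in
the orthonormal basis $(\Psi_\rho)$. The products are holomorphic in
$(Q,\tau,\lambda)$ for surfaces, and polynomial in $(Q,\lambda)$ for
Grassmannians at $\tau=0$. The locus where the product of $X$ is
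semisimple is connected, so the same holds at $\lambda=0$ by analytic
continuation. This proves (2).
\end{proof}

When $X$ is a Grassmannian, each Taylor coefficient of the potential of
$X^{(n)}$ at $Q=1$, $\tau=0$ is a finite sum, since $c_1$ is ample.
A formal Frobenius manifold over $\bC$ which is semisimple at the
origin converges, by Cotti's theorem \cite{Cotti}. Together with
Theorem~\ref{th:crc} and Propositions~\ref{prop:surface} and
\ref{prop:fock}, this proves convergence and generic semisimplicity in
all cases of Theorem~\ref{th:main}.

\section{Derived category of coherent sheaves}

Fix a semisimple point of $X$ as in Proposition~\ref{prop:fock}.
Put $u_\rho=\sum n_iu_i$, and choose a phase $\phi$ which is admissible
for the $u_i$ and for the $u_\rho$. By Section~\ref{sec:stokes}, the
asymptotic basis of $X$ is $f_i=\fs(\scE_i)$ for a full exceptional
collection $(\scE_i)_{i=1}^N$. Order the tuples $\rho$ by decreasing
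$\Imag(e^{-\ii\phi}u_\rho)$. Break ties by increasing $\sum i\,n_i$,
and any remaining ties arbitrarily.

\begin{theorem}[Elagin \cite{Elagin}, Krug--Sosna \cite{KS}]
$(\scE_\rho)$ is a full exceptional collection on $X^{(n)}$.
\end{theorem}

\begin{proof}
We recall the argument in order to check our ordering. The objects
$\scE_{a(1)}\boxtimes\dots\boxtimes\scE_{a(n)}$ generate
$D^b\coh(X^n)$. By the K\"unneth formula, the $\Ext$ groups from the
object for $a$ to that for $b$ vanish unless $a(j)\le b(j)$ for all
$j$, and they equal $\bC$ if $a=b$. By Frobenius reciprocity, the
$\scE_\rho$ are exceptional and generate, and those with the same
$(n_i)$ are mutually orthogonal. If $a(j)\le b(j)$ for all $j$ and
$a\ne b$, then
\[
 \sum_j\Imag(e^{-\ii\phi}u_{a(j)})\ge\sum_j\Imag(e^{-\ii\phi}u_{b(j)})
 \quad\text{and}\quad\sum_ja(j)<\sum_jb(j).
\]
So all morphisms go forward in our order.
\end{proof}

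By Proposition~\ref{prop:fock}(1), $\fs(\scE_\rho)=f_\rho$. Since
$e^{ku_i/z}f_i(z/k)\to\Psi_i$ for every $k$, formula \eqref{eq:frho}
gives
\[
 e^{u_\rho/z}\,\fs(\scE_\rho)\to\Psi_\rho\qquad
 (z\to0,\ |\arg z-\phi|<\pi/2+\epsilon).
\]
The $\Psi_\rho$ are the normalized idempotents by
Proposition~\ref{prop:fock}(2), and the first equation in
\eqref{eq:qde} shows that the $u_\rho$ are their eigenvalues.
So $(\fs(\scE_\rho))$ is the asymptotic basis of $X^{(n)}$.

If $X$ is a surface, Theorem~\ref{th:crc} shows that the full
exceptional collection $(\FM^{-1}(\scE_\rho))$ gives the asymptotic
basis of $X^{[n]}$ at $y=e^{-\pi\ii}$. Lemma~\ref{lem:transport} carries
this property back along $\gamma$ to the domain of convergence.
This completes the proof of Theorem~\ref{th:main}.

\section{A combinatorial identity}

For $1\le i\le N$, take infinite sets of variables $\xi_i=(\xi_{ik})_k$
and $\eta_i=(\eta_{ik})_k$. Put $s_\rho(\xi)=\prod_is_{\rho^i}(\xi_i)$,
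where $s_{\rho^i}$ is the Schur function.

\begin{theorem}\label{th:identity}
Let $S_{ij}=\chi(\scE_i,\scE_j)$ be the Stokes matrix of $X$ chosen
above. Then the entry $S_{\rho\nu}$ of the Stokes matrix of $X^{(n)}$
is the coefficient of $s_\rho(\xi)s_\nu(\eta)$ in
\[
 \prod_{i,j=1}^N\prod_{k,l}(1-\xi_{ik}\eta_{jl})^{-S_{ij}}.
\]
If $X$ is a surface, this is also the Stokes matrix of $X^{[n]}$, up to
signs and the braid group action.
\end{theorem}

\begin{proof}
The pairing $[f_\rho,f_\nu)$ factors over cycles, so \eqref{eq:frho}
gives
\[
 S_{\rho\nu}=\frac1{n!}\sum_{h\in\frakS_n}\sum_{a,b}
 \chi^\rho_a(h)\chi^\nu_b(h)\prod_cS_{a(c)b(c)}.
\]
By Frobenius's formula,
$\sum_\rho\chi^\rho_a(h)s_\rho(\xi)=\prod_cp_{|c|}(\xi_{a(c)})$, where
$p_k$ is the power sum and the sizes of the $\rho^i$ are those of the
fibers of $a$. Put $\omega_k=\sum_{i,j}S_{ij}p_k(\xi_i)p_k(\eta_j)$.
Then
\[
 \sum_{\rho,\nu}S_{\rho\nu}s_\rho(\xi)s_\nu(\eta)
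 =\frac1{n!}\sum_{h\in\frakS_n}\prod_c\omega_{|c|}.
\]
This is the part of bidegree $(n,n)$ of $\exp(\sum_k\omega_k/k)$, which
is the stated product. The last assertion follows from
Theorem~\ref{th:crc}.
\end{proof}

For a Grassmannian, the matrix $(S_{ij})$ is, up to signs and the braid
group action, the matrix of binomial determinants found in \cite{Ueda}.

\end{document}
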